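\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bK}{{\bf K}}
\newcommand{\sd}{{\mathsf d}}
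\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GK}{GKdim}

\begin{document}

\title[Essential normality on matrix varieties]
{Essential normality and the $C^*$-algebras of noncommutative matrix varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cQ$ be a homogeneous ideal of noncommutative polynomials which contains the
polynomial identities of the $n\times n$ matrices, and let $\bS$ be the universal
model of the variety $\cV_\cQ$ of all row contractions annihilated by $\cQ$. We prove
a noncommutative form of Arveson's essential normality conjecture: every central
polynomial of $\bS$ is central in $C^*(\cV_\cQ)$ modulo the compact operators. Modulo
the compacts, these operators generate an ideal isomorphic to the algebra of
equivariant $M_n$-valued $C_0$-functions on the irreducible coisometric $n\times n$
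points of the variety. If there are no irreducible points of smaller size, this
determines all the representations of $C^*(\cV_\cQ)$, and the commutators belong to
the Schatten class $\mathcal S_p$ for every $p$ greater than the Gelfand--Kirillov
dimension. The variety may be singular and the ideal need not be radical. The case
$n=1$ is the recently proved Arveson--Douglas conjecture for homogeneous ideals.
Central polynomials cannot be replaced by arbitrary central elements: we construct a
prime algebra, finite over its center, whose center is not essentially normal and
whose $C^*$-algebra is not of type~I.
\end{abstract}

\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Central polynomials and matrix concomitants
\item[2.] Berezin kernels on the manifold of irreducible tuples
\item[3.] Localization of polynomial ideals
\item[4.] Essential normality of central polynomials
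\item[5.] Representations, Schatten estimates, and dilations
\item[6.] A matrix variety whose $C^*$-algebra is not of type I
\end{enumerate}
\quad References
}

\section*{Introduction}

Fix $d\geq 2$. Let $\cP=\CC\langle Z_1,\ldots,Z_d\rangle$ be the algebra of
noncommutative polynomials and $\cP_N$ its part of degree $N$. The full Fock space
$F^2$ is the completion of $\cP$ in which the words $Z_\alpha$ are orthonormal, and
$W_i$ denotes left multiplication by $Z_i$. A proper homogeneous two-sided ideal
$\cQ\subset\cP$ determines the {\it noncommutative variety}
$$
\cV_\cQ(\cH):=\Big\{X\in B(\cH)^d:\ \sum_i X_iX_i^*\leq I,\ \ q(X)=0
\text{ for all } q\in\cQ\Big\}.
$$
Its {\it universal model} is the tuple $\bS_i:=PW_i|_{\cN_\cQ}$, where $P$ is the
projection onto $\cN_\cQ:=F^2\ominus\cQ$. We write $\cN_N:=\cN_\cQ\cap\cP_N$. The
unital $C^*$-algebra $C^*(\cV_\cQ)$ generated by $\bS$ contains the compact operators
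$\cK$, and $I-\sum\bS_i\bS_i^*$ is the projection onto the constants.

Popescu (\cite{Po1}, \cite[Theorem 5.5]{Po2}) proved that each element of the variety
is the compression of $(\bS\otimes I)\oplus\pi(\bS)$ to a co-invariant subspace, where
$\pi$ is a representation of $C^*(\cV_\cQ)/\cK$. This leaves the problem of finding
these representations. Already for commuting variables, the assertion that they all
come from boundary points of the variety is Arveson's essential normality conjecture,
which was settled only in November 2026 (\cite{BD}, \cite{DFT1}). In this paper we
treat varieties whose points are matrices.

Let $\cI_n\subset\cP$ be the ideal of polynomials vanishing on $M_n^d$. We call
$\cV_\cQ$ a {\it matrix variety of size $n$} if $\cI_n\subset\cQ$. Examples are the
ideal of any cone in $M_n^d$ and every homogeneous $\cQ$ for which $\cP/\cQ$ is a
prime algebra with a polynomial identity. The case $n=1$ is the commutative one. A
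{\it central polynomial} is a polynomial without constant term whose values on $M_n^d$
are scalar matrices. These polynomials form a graded algebra $\cZ_n$, and we also
regard them as scalar functions on $M_n^d$. A tuple $X\in M_n^d$ is {\it irreducible}
if the words $X_\alpha$, $|\alpha|\geq1$, span $M_n$. In particular, the zero tuple is
not irreducible. Set
$$
\partial_n\cV_\cQ:=\Big\{X\in\cV_\cQ(\CC^n):\ X\text{ is irreducible and }
\sum_i X_iX_i^*=I\Big\},
$$
and let $C_0(\partial_n\cV_\cQ,M_n)^{U(n)}$ be the $n$-homogeneous $C^*$-algebra of
continuous functions $F$ which vanish at infinity and satisfy $F(uXu^*)=uF(X)u^*$ for
$u\in U(n)$.

Our main result (Theorems \ref{main} and \ref{structure}) says that, for every matrix
variety of size $n$,
$$
[c(\bS)^*,\bS_i]\in\cK\quad(c\in\cZ_n)\qquad\text{and}\qquad
\cJ/\cK\cong C_0(\partial_n\cV_\cQ,M_n)^{U(n)},
$$
where $\cJ$ is the closed ideal generated by $\cK$ and the operators $c(\bS)$. If the
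variety has no irreducible points of size less than $n$, then (Theorem \ref{complete})
there is an exact sequence
$$
0\to\cK\to C^*(\cV_\cQ)\to C(\partial_n\cV_\cQ,M_n)^{U(n)}\to0,
$$
and $[z(\bS)^*,\bS_i]\in\mathcal S_p$ for every central element $z$ of $\cP/\cQ$ and
every $p>\GK(\cP/\cQ)$. When $n=1$ the extra hypothesis is empty, and these are the
conjectures of Arveson and Douglas for homogeneous ideals.

In commuting variables, the Fock norm of a homogeneous polynomial is a multiple of an
$L^2$ norm, and the known proofs start from this fact. We have no such formula for the
quotient norm on $\cP/\cI_n$. The first two sections provide a substitute. In
Section~1, we show that, after multiplication by a fixed central polynomial, the
quotient norm is dominated by the supremum over the coisometric $n\times n$ tuples, up
to a factor which is polynomial in the degree. In Section~2, we remove this factor
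locally. For this we use a Berezin kernel on the manifold of similarity classes of
irreducible tuples, whose K\"ahler potential is the Perron--Frobenius eigenvalue of
the map $R\mapsto\sum X_iRX_i^*$.

Section~3 contains a commutative estimate which allows us to multiply the elements of
a polynomial ideal by smooth cutoff functions. It is a version, for general weights,
of the lifting theorem of Ding, Fang, and Tang \cite[Theorem E]{DFT1}, and its proof
rests on the same ideas as theirs. In Section~4, we combine these results to obtain
essential normality.

In Section~5, we determine the representations and prove the Schatten estimates. As
applications, we obtain explicit dilations, compute $C^*(\cV_\cQ)/\cK$ for the
three-dimensional Sklyanin algebras of finite order prime to $3$, and derive a result
for the Azumaya locus of an arbitrary noetherian or semiprime quotient of $\cP$.

In Section~6, we show that the representations which annihilate $\cJ$ can be wild.
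There is a prime algebra $\cP/\cQ$ of $3\times3$ matrices, finite over its center,
such that $C^*(\cV_\cQ)$ is not of type~I and a central element of degree one is not
essentially normal.

We mention some earlier work. The commutative conjectures go back to \cite{Arv1},
\cite{Arv2}, and \cite{Do}. Important cases were proved by Guo and Wang \cite{GW} and
by Engli\v s and Eschmeier \cite{EE}. The general case is due to Bruce and Dor-On
\cite{BD} and, independently, to Ding, Fang, and Tang \cite{DFT1}; see \cite{DFT2} for
nonhomogeneous submodules. In noncommuting variables, $C^*(\cV_\cQ)/\cK$ is the
Cuntz--Pimsner algebra of a subproduct system (\cite{SS}, \cite{Vi}). It has been
studied for monomial ideals \cite{KS} and for ideals with group or quantum group
symmetry (\cite{AK}, \cite{HN}), and it is related to Berezin quantization in
\cite{An}. Homogeneous $C^*$-algebras of matrix concomitants were brought into
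noncommutative function theory by Griesenauer, Muhly, and Solel \cite{GMS}. The
coherent vectors behind Section~2 are the matrix product states of \cite{FNW}, whose
K\"ahler geometry is studied in \cite{HMOV}. We consider only homogeneous ideals in
one ball, and not the general polydomains of \cite{Po2}.

Throughout, $C$ and $\eta$ denote positive constants which do not depend on the degree
$N$ and may change from line to line.

\section{Central polynomials and matrix concomitants}

In this section, we compare the Fock norm modulo $\cI_n$ with the supremum norm
$\|\cdot\|_\Sigma$ on
$$
\Sigma:=\Big\{X\in M_n^d:\ \sum_iX_iX_i^*=I\Big\}.
$$
An {\it invariant} is a polynomial function on $M_n^d$ which is constant on similarity
classes. A {\it concomitant} is a polynomial map $G:M_n^d\to M_n$ with
$G(gXg^{-1})=gG(X)g^{-1}$ for $g\in GL_n$. We use the following standard facts
(\cite{Art}, \cite{Pr}). The algebra of invariants is finitely generated, and each of
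its characters is the evaluation at a tuple. A tuple which has the same invariants as
an irreducible tuple is similar to it. The irreducible tuples form a principal
$PGL_n$-bundle over a connected complex manifold $\cM$ of dimension
$\kappa:=(d-1)n^2+1$.

A central polynomial $c$ vanishes at each tuple $X$ which is not irreducible. This is
clear if $n=1$. If $n\geq2$, let $X'$ be the restriction of $X$ to a proper nonzero
invariant subspace. Since $c(X'\oplus0)=c(X')\oplus0$ is scalar, we have $c(X')=0$,
and so $c(X)=0$.

For $X,Y\in M_n^d$, define $E_{X,Y}:M_n\to M_n$ by $E_{X,Y}(R):=\sum_iX_iRY_i^*$. Then
$$
\tr E_{X,Y}^l=\tr k_{l,Y}(X),\qquad\text{where }\
k_{l,Y}:=\sum_{|\alpha|=l}\overline{\tr Y_\alpha}\,Z_\alpha\in\cP_l .
$$
If $Y\in\Sigma$, then
$\|k_{l,Y}\|^2\leq n\sum_{|\alpha|=l}\tr Y_\alpha Y_\alpha^*=n^2$. We view tuples as
$n\times nd$ matrices and give $\Sigma$ its $U(n)\times U(nd)$-invariant probability
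measure.

\begin{lemma}\label{traces}
Let $p$ be a homogeneous invariant of degree $N$. There is a function $\tilde p$ with
$\|\tilde p\|_{L^2(\Sigma)}\leq(N+1)^{n^2d}\|p\|_\Sigma$ such that
$$
p(X)=\frac1{N!}\sum_{\pi\in\mathfrak S_N}\int_\Sigma\tilde p(Y)
\prod_{\zeta}\tr k_{|\zeta|,Y}(X)\,dY,
$$
where $\zeta$ runs over the cycles of the permutation $\pi$.
\end{lemma}

\begin{proof}
By the Cauchy decomposition, the homogeneous polynomials of degree $N$ on the
$n\times nd$ matrices form a direct sum of inequivalent irreducible
$U(n)\times U(nd)$-modules $\cH_\mu$, indexed by the partitions $\mu$ of $N$ with at
most $n$ parts. Let $s_\mu$ be the Schur character. By Schur orthogonality, the
reproducing kernel of $\cH_\mu\subset L^2(\Sigma)$ is $s_\mu(I_{nd})s_\mu(XY^*)$.
Write $p=\sum p_\mu$ and set
$\tilde p:=\sum_\mu s_\mu(I_{nd})s_\mu(I_n)^{-1}p_\mu$. Then $\tilde p$ is invariant
under unitary conjugation, and it satisfies the required bound because
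$s_\mu(I_{nd})\leq\dim\cH_\mu\leq(N+1)^{n^2d}$. Moreover,
$$
p(X)=\int_\Sigma\tilde p(Y)\,h(XY^*)\,dY,\qquad h:=\sum_\mu s_\mu(I_n)s_\mu .
$$
Replace $Y$ by $uYu^*$ and average over $u\in U(n)$. The factor $h(XY^*)$ becomes
$\int h(E_{X,Y}(u)u^*)\,du$. By the case $d=1$ of the kernel formula, $h(vu^*)$ is the
reproducing kernel in $L^2(U(n))$ of the homogeneous polynomials of degree $N$ on
$M_n$. The last integral is therefore the trace of the map $q\mapsto q\circ E_{X,Y}$
on this space, which equals $\frac1{N!}\sum_\pi\prod_\zeta\tr E_{X,Y}^{|\zeta|}$.
\end{proof}

\begin{definition}
A homogeneous invariant $b$ of degree $r\geq1$ is called a conductor if there is $C$
with the following property. For every homogeneous concomitant $G$ of degree $N$,
there is $f\in\cP_{N+r}$ such that
$$
f=bG\ \text{ on } M_n^d\qquad\text{and}\qquad\|f\|\leq C(N+1)^C\|G\|_\Sigma .
$$
\end{definition}

Taking $G=pI$, we see that $bp$ is given by a central polynomial for every invariant
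$p$. In particular, we may regard $b$ itself as an element of $\cZ_n\cap\cP_r$.

\begin{theorem}\label{conductor}
For every irreducible $X\in M_n^d$ there is a conductor $b$ with $b(X)\neq0$. Every
homogeneous central polynomial has a power which is a conductor.
\end{theorem}

\begin{proof}
Put $\nu:=n^2$. For words $v_0,\ldots,v_\nu$, consider the Capelli expression
$$
\gamma(a_1,\ldots,a_\nu):=\sum_{\tau\in\mathfrak S_\nu}\operatorname{sgn}(\tau)\,
v_0a_{\tau(1)}v_1\cdots a_{\tau(\nu)}v_\nu .
$$
The Capelli polynomial with $n^2$ alternating variables is not an identity of $M_n$
\cite{Ro}. Hence we can fix nonempty words $a_i,v_i$ such that
$\gamma:=\gamma(a_1,\ldots,a_\nu)$ does not vanish at $X$. An alternating form of top
degree on $M_n$ transforms by the determinant. This gives Razmyslov's identity
\cite{Ra}
$$
n\tr(k)\,\gamma(a_1,\ldots,a_\nu)=\sum_{i=1}^\nu\gamma(a_1,\ldots,ka_i,\ldots,a_\nu)
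\quad\text{on } M_n^d,
$$
valid for all polynomials $k,a_1,\ldots,a_\nu$. The Fock norm is multiplicative on
homogeneous polynomials. Applying the identity $m$ times, we find that, for
homogeneous $k_j$ with $\|k_j\|\leq n$, the concomitant
$\tr(k_1)\cdots\tr(k_m)\gamma$ is given by a homogeneous polynomial of norm at most
$\nu!\,\nu^m$. If $m(\pi)$ is the number of cycles of $\pi$, then
$$
\frac1{N!}\sum_{\pi\in\mathfrak S_N}\nu^{m(\pi)}=\binom{N+\nu-1}{N}.
$$
Lemma \ref{traces} now shows that, for every homogeneous invariant $p$ of degree $N$,
the concomitant $p\gamma$ is given by a homogeneous polynomial of norm at most
$C(N+1)^C\|p\|_\Sigma$.

Since $\gamma(X)\neq0$, there are polynomials $e_1,\ldots,e_\nu$ of the form
$Z_\alpha\gamma Z_\beta$ whose values at $X$ form a basis of $M_n$. Set
$b:=\det[\tr(e_ie_j)]$, so that $b(X)\neq0$. If $G$ is a homogeneous concomitant of
degree $N$, Cramer's rule gives
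\begin{equation}\label{cramer}
bG=\sum_ip_ie_i,\qquad p_i=\sum_jb_{ij}\tr(e_jG),
\end{equation}
where $b_{ij}$ are the cofactors. Each $p_i$ is a homogeneous invariant of degree
$N+O(1)$ with $\|p_i\|_\Sigma\leq C\|G\|_\Sigma$. Therefore $b$ is a conductor.

The conductors are the homogeneous elements of an ideal in the algebra of invariants.
By what we have just proved, central polynomials vanish on the zero set of this ideal.
The second assertion follows from Hilbert's Nullstellensatz.
\end{proof}

Since $bp\in\cZ_n$ for all invariants $p$, it also follows that $\cZ_n$ separates the
points of $\cM$.

\section{Berezin kernels on the manifold of irreducible tuples}

In this section, we show that, locally on $\cM$, the Fock norm modulo $\cI_n$ behaves
like a weighted $L^2$ norm.

Let $X$ be irreducible. By the Perron--Frobenius theorem for positive maps \cite{EH},
the spectral radius $\lambda(X)$ of $E_{X,X}$ is a positive, algebraically simple
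eigenvalue, and the corresponding eigenvectors of $E_{X,X}$ and of its adjoint are
positive definite. All the other eigenvalues have smaller real part. Thus $\lambda$ is
a smooth function on $\cM$, and each point of $\cM$ is represented by a {\it balanced}
tuple, that is, one with $\sum X_iX_i^*=\lambda(X)I$. This tuple is unique up to
unitary equivalence, and there is a unique $\sigma_X>0$ such that
$$
\sum_iX_i^*\sigma_XX_i=\lambda(X)\sigma_X,\qquad\tr\sigma_X=1 .
$$
The equivariant $M_n$-valued functions on the irreducible tuples are the sections of a
holomorphic bundle over $\cM$. We give this bundle the Hermitian metric
$\langle G,H\rangle_x:=\tr(G(X)\sigma_X^{-1}H(X)^*)$, where $X$ is a balanced
representative of $x$. We also fix a Riemannian distance on $\cM$.

For $N\geq1$ and a formal power series $f$ with homogeneous components $f_m$, set
$$
B_Nf:=\sum_{m\geq0}\Big(\frac{N^m}{m!}\Big)^{1/2}f_m .
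$$
If $f\in F^2$, this series defines an entire function on $M_n^d$, and hence a
holomorphic section over $\cM$. The associated {\it Berezin kernel} is
$$
\bK_N(X,y)G:=\sum_\alpha\frac{N^{|\alpha|}}{|\alpha|!}
\langle G,Z_\alpha\rangle_y\,X_\alpha,\qquad X\in M_n^d,\ y\in\cM .
$$
For $x\in\cM$, it induces a map $\bK_N(x,y)$ from the fiber at $y$ to the fiber at
$x$. If $e_{jl}$ are the matrix units, then
\begin{equation}\label{entries}
\sum_\alpha\frac{N^{|\alpha|}}{|\alpha|!}(X_\alpha)_{ij}\overline{(Y_\alpha)_{kl}}
=\big[e^{NE_{X,Y}}(e_{jl})\big]_{ik}.
\end{equation}

\begin{lemma}\label{kernel}
Let $K\subset\cM$ be compact.
\begin{enumerate}
\item[(i)] For $x,y\in K$,
$$\|\bK_N(x,y)\|\leq Ce^{N(\lambda(x)+\lambda(y))/2}e^{-\eta N\dist(x,y)^2}.$$
\item[(ii)] Let $U\supset K$ be open. For $y\in K$ and all $X\in\Sigma$ which do not
represent a point of $U$,
$$\|\bK_N(X,y)\|\leq Ce^{N(1+\lambda(y))/2}e^{-\eta N}.$$
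\item[(iii)] In local holomorphic trivializations, for $x\in K$ and $y$ close to $x$,
$$
\bK_N(x,y)=e^{N\lambda(x,y)}a(x,y)+O\big(e^{N(\lambda(x)+\lambda(y))/2-\eta N}\big),
$$
where $a$ is smooth, $a(x,x)=id$, $\lambda(x,x)=\lambda(x)$, and
$\lambda(x,y)=\overline{\lambda(y,x)}$ is holomorphic in $x$. The Levi form $L_x$ of
$\lambda$ is positive definite, and
$$
D(x,y):=\lambda(x)+\lambda(y)-2\operatorname{Re}\lambda(x,y)=L_x(y-x)+O(|y-x|^3).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be balanced, and let $X$ be any tuple with $\sum X_iX_i^*=\ell I$. Give $M_n$
the Hilbert norm $\|R\|_Y^2:=\tr(R\sigma_YR^*)$. Expanding the squares, we obtain
\begin{equation}\label{dissip}
\sum_i\|X_i^*R-RY_i^*\|_Y^2
=(\ell+\lambda(Y))\|R\|_Y^2-2\operatorname{Re}\langle E_{X,Y}R,R\rangle_Y .
\end{equation}
Let $\delta(X,Y)^2$ be the minimum of the left-hand side over $\|R\|_Y=1$. Then
$$
\|e^{NE_{X,Y}}\|_Y\leq\exp\big(\tfrac N2(\ell+\lambda(Y)-\delta(X,Y)^2)\big).
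$$
If $R\neq0$ and $X_i^*R=RY_i^*$ for all $i$, then $\ker R$ is invariant under the
$Y_i^*$, so $R$ is invertible. Thus the continuous function $\delta$ vanishes only
when $X$ is similar to $Y$. Part (ii) follows from \eqref{entries} and compactness. If
$X,Y$ are balanced representatives of $x,y\in K$ and $\delta(X,Y)$ is small, then
compactness also shows that a minimizing $R$ has a uniformly bounded inverse. Hence
$R^*X(R^*)^{-1}-Y=O(\delta(X,Y))$. This gives $\dist(x,y)\leq C\delta(X,Y)$ and
proves (i).

To prove (iii), choose representatives $X(x)$ depending holomorphically on $x$. The
map $E_{X(x),X(y)}$ is holomorphic in $(x,\bar y)$. Near the diagonal it has a simple
eigenvalue $\lambda(x,y)$ extending $\lambda$, and the real parts of its other
eigenvalues are smaller by a fixed amount. Splitting off the spectral projection in
\eqref{entries} gives the expansion. For $X=Y$ balanced, this projection is
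$R\mapsto\tr(\sigma_XR)I$. Its contribution to \eqref{entries} is
$e^{N\lambda}\delta_{ik}(\sigma_X)_{lj}$, and so
$a(x,x)G=G\sigma_X^{-1}\sigma_X=G$. The symmetry of $\lambda(x,y)$ follows from
$E_{X,Y}(R)^*=E_{Y,X}(R^*)$, and the expansion of $D$ is Taylor's formula. Finally,
\eqref{dissip} applied to an eigenvector shows that
$D\geq\delta^2\geq\eta\dist^2$. Therefore $L_x>0$.
\end{proof}

Let $dV$ be the measure on $\cM$ which, in local coordinates, is
$\pi^{-\kappa}\det L_x$ times Lebesgue measure. For a section $G$ over $U\subset\cM$,
we write
$$
\|G\|_U^2:=N^\kappa\int_U|G|^2e^{-N\lambda}\,dV ,
$$
leaving the dependence on $N$ implicit. By Lemma \ref{kernel}(i) and the Schur test,
for each relatively compact $U$ the kernels $\bK_N$ define uniformly bounded operators
in these norms. Consequently,
\begin{equation}\label{bessel}
\|B_Nf\|_U\leq C\|f\|,\qquad f\in F^2 .
\end{equation}
The adjoint $B_N^*u\in F^2$ is thus defined for compactly supported square integrable
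sections $u$. It is orthogonal to $\cI_n$, and $\Pi_N:=B_NB_N^*$ is the integral
operator with kernel $\bK_N$. The next proof is the usual first order argument for
asymptotic Bergman kernels (compare \cite{BBS}).

\begin{lemma}\label{reproduce}
Let $U\Subset\cM$ be open and $\phi\in C_c^\infty(U)$. For every holomorphic section
$G$ over $U$,
$$\|\Pi_N(\phi G)-\phi G\|_U\leq CN^{-1/2}\|G\|_U .$$
\end{lemma}

\begin{proof}
By Lemma \ref{kernel}, up to an operator of norm $O(e^{-\eta N})$, we need only
consider points $x$ near $\supp\phi$, integrate over a small fixed ellipsoid
$\Omega_x=\{y:L_x(y-x)<\rho^2\}\subset U$, and keep the leading term of $\bK_N$. The
function $\tilde G(y):=e^{N(\lambda(x)-\lambda(y,x))}G(y)$ is holomorphic, and the
integral becomes
$$
(N/\pi)^\kappa\int_{\Omega_x}e^{-ND(x,y)}a(x,y)\phi(y)\det L_y\;\tilde G(y)\,dy .
$$
Replace $D(x,y)$ by $L_x(y-x)$ and $a(x,y)\phi(y)\det L_y$ by $\phi(x)\det L_x$. By
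the mean value property, the result is $(1+O(e^{-\eta N}))\phi(x)G(x)$. To estimate
the error, note that
$$
|\tilde G(y)|e^{-N\lambda(x)/2}=|G(y)|e^{-N\lambda(y)/2}e^{ND(x,y)/2}.
$$
Hence, for small $\rho$, the error multiplied by $e^{-N\lambda(x)/2}$ is at most
$$
CN^\kappa\int_{\Omega_x}\big(|y-x|+N|y-x|^3\big)e^{-NL_x(y-x)/4}\,
|G(y)|e^{-N\lambda(y)/2}\,dy .
$$
By the Schur test, this kernel has norm $O(N^{-1/2})$.
\end{proof}

From now on, sections and power series are allowed to depend on $N$. The constants in
our conclusions depend only on the fixed data and on the constants in the hypotheses.

\begin{definition}
Let $U\Subset\cM$ be open. Holomorphic sections $G$ over $U$ are concentrated in $U$
if $\|G\|_U=O(N^C)$ and $\|G\|_{U\setminus K}=O(e^{-\eta N})$ for some fixed compact
set $K\subset U$. Formal power series $f$ are localized in $U$ if $B_Nf$ is entire on
$M_n^d$, is concentrated in $U$, and, for some such $K$, satisfies
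$e^{-N/2}B_Nf(X)=O(e^{-\eta N})$ uniformly over all $X\in\Sigma$ which do not
represent a point of $K$.
\end{definition}

By Lemma \ref{kernel}, if $u$ is supported in a fixed compact subset of $U$ and
$\|u\|_U=O(N^C)$, then $B_N^*u$ is localized in $U$.

\begin{proposition}\label{sampling}
\begin{enumerate}
\item[(i)] If $G$ is concentrated in $U$ and $A>0$, then there are sections $u$,
supported in a fixed compact subset of $U$, such that
$$
\|u\|_U\leq C\|G\|_U+O(N^{-A})\quad\text{and}\quad\|G-\Pi_Nu\|_U=O(N^{-A}).
$$
\item[(ii)] If $f$ is localized in $U$ and $b$ is a conductor of degree $r$, then
there are sections $u$, supported in a fixed compact subset of $U$, such that
$\|u\|_U\leq C\|B_Nf\|_U+O(N^{-1})$ and
$$
\dist\big(b\,f_{N-r}-b\,(B_N^*u)_{N-r},\ \cI_n\big)=O(N^{-1}).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\chi_j\in C_c^\infty(U)$ with $\chi_1=1$ near $K$ and $\chi_{j+1}=1$ near
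$\supp\chi_j$. Set $G_0:=G$ and $G_j:=G_{j-1}-\Pi_N(\chi_jG_{j-1})$. By Lemma
\ref{kernel}(i) and induction, $\|(1-\chi_j)G_{j-1}\|_U=O(e^{-\eta N})$. Lemma
\ref{reproduce} then gives
$\|G_j\|_U\leq CN^{-1/2}\|G_{j-1}\|_U+O(e^{-\eta N})$. Part (i) follows with
$u:=\sum_{j\leq l}\chi_jG_{j-1}$, for a sufficiently large fixed $l$.

To prove (ii), apply (i) to $G=B_Nf$ and set $h:=f-B_N^*u$. Then $h$ is localized in
$U$ and $\|B_Nh\|_U=O(N^{-A})$. On the compact set associated with $h$, we use the
submean inequality on balls of radius $1/N$. On the rest of $\Sigma$, we use the
definition of localization. This gives $\|B_Nh\|_\Sigma=O(N^{\kappa-A}e^{N/2})$.
Averaging over the circle action on $\Sigma$ and using Stirling's formula, we obtain
$\|h_{N-r}\|_\Sigma=O(N^{\kappa+1-A})$. Since $b$ is a conductor, $bh_{N-r}$ is
congruent modulo $\cI_n$ to a polynomial of norm $O(N^{-1})$, provided that $A$ is
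large enough.
\end{proof}

\section{Localization of polynomial ideals}

This section concerns commuting variables. As in \cite{DFT1}, the ingredients are the
compactness of the Hilbert scheme and metrics of bounded curvature, at the scale
$N^{-1/2}$, on the terms of a resolution. We include a proof because we need weights
other than the Fubini--Study weight.

Let $\varphi$ be a smooth real function on $\CC^\kappa$ with bounded second
derivatives and uniformly positive Levi form. Write
$\|G\|_{\varphi,U}^2:=\int_U|G|^2e^{-N\varphi}$.

\begin{proposition}\label{cutoff}
Let $\mathfrak a\subset\CC[z_1,\ldots,z_\kappa]$ be an ideal, let
$U'\subset U\Subset\CC^\kappa$ be open, and let $\phi\in C_c^\infty(U')$. There are
$a_1,\ldots,a_m\in\mathfrak a$ and $C$ such that, for all large $N$ and all
$G\in\mathfrak a$, there are entire functions $H_j$ with
$$
\Big\|\sum_ja_jH_j-\phi G\Big\|_{\varphi,U}\leq CN^{-1/2}\|G\|_{\varphi,U'},\qquad
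\|H_j\|_{\varphi,U}\leq CN^C\|G\|_{\varphi,U'} .
$$
\end{proposition}

\begin{proof}
We may assume that $\mathfrak a\neq0$.

{\it Step 1. A compact family of resolutions.}
Let $\WW$ be the space of affine functions on $\CC^\kappa$. Its symmetric algebra is
the homogeneous coordinate ring of $\mathbb P^\kappa$. Let $\mathfrak H$ be the
Hilbert scheme of the subschemes of $\mathbb P^\kappa$ which have the same Hilbert
polynomial as the closure of the scheme defined by $\mathfrak a$. It is compact, the
affine group acts on it, and there is $r$ such that the saturated ideals $I_h$,
$h\in\mathfrak H$, are all $r$-regular \cite{Mu}. The space
$E_0(h):=(I_h)_r\subset\WW^{\otimes r}$ depends continuously on $h$. By \cite{EG},
$(I_h)_{\geq r}$ has a linear free resolution, of length at most $\kappa$. Its
successive spaces of linear syzygies
$$
E_p(h)\subset\WW\otimes E_{p-1}(h)\subset\WW^{\otimes(p+r)}
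$$
have dimensions determined by the Hilbert polynomial, so they also depend continuously
on $h$. On $\CC^\kappa$ we obtain an exact sequence of analytic sheaves
$$
0\to E_\kappa\otimes\cO\xrightarrow{\ \sd\ }\cdots\xrightarrow{\ \sd\ }
E_0\otimes\cO\xrightarrow{\ \sd\ }\cO ,
$$
where $\sd$ evaluates the first tensor factor for $p\geq1$ and the whole polynomial
for $p=0$. Put $\cR_p:=\sd(E_p\otimes\cO)$, so that $\cR_0$ is the ideal sheaf. For
$x\in\CC^\kappa$, let $|\cdot|_x$ be the norm on the tensor powers of $\WW$ for which
$1,z_1-x_1,\ldots,z_\kappa-x_\kappa$ are orthonormal.

We claim that there are $\theta\in(0,1)$ and $C$, independent of $h$, such that every
bounded section $F$ of $\cR_p$ on the unit ball satisfies
\begin{equation}\label{local}
F=\sd H\ \text{ on }\BB(0,\theta),\qquad
\sup_{\BB(0,\theta)}|H|_0\leq C\sup_{\BB(0,1)}|F|_0
\end{equation}
for some holomorphic $H$. By compactness, it suffices to prove this for $h$ near a
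given $h_0$. We identify $E_p(h)$ with $E_p(h_0)$ by orthogonal projection. For a
compact polycylinder $L$, let $A(L)$ be the Banach algebra of functions continuous on
$L$ and holomorphic inside. By Douady's theorem on privileged neighborhoods
\cite[\S7]{Dy}, there is such a neighborhood $L\subset\BB(0,1)$ of $0$ for which the
complex $E_\bullet\otimes A(L)\to A(L)$ belonging to $h_0$ is exact at each
$E_p\otimes A(L)$ and has closed complemented ranges. Thus there are bounded maps $s$
with $s^2=0$ such that $T:=\sd s+s\sd$ is the identity on each $E_p\otimes A(L)$ when
$h=h_0$. For $h$ near $h_0$, we then have $\|T^{-1}\|\leq2$. By Cartan's Theorem B,
$F=\sd H'$ on the unit ball. Set $H:=s\sd T^{-1}H'$. Then $\sd H=F$ and $TH=sF$, which
proves \eqref{local}.

{\it Step 2. Cohomology with bounds.}
Pass to the coordinates $w=\sqrt Nz/R$, where $R$ will be fixed shortly. In these
coordinates, $\mathfrak a$ corresponds to another point of $\mathfrak H$, and we use
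the associated spaces $E_p$ and norms $|\cdot|_x$. The weight $\Phi:=N\varphi$ has
second derivatives at most $CR^2$ and Levi form at least $\eta R^2$. In a basis of
$E_p$ which is orthonormal at $x$, the Gram matrix of $|\cdot|_{x'}$ is a polynomial
in $x'-x$ and its conjugate, with coefficients bounded in terms of $\kappa$ and $r$.
The metric $x\mapsto|\cdot|_x$ on the trivial bundle $E_p$ therefore has uniformly
bounded curvature. Fix $R$ so large that $|\cdot|_x^2e^{-\Phi(x)}$ has Nakano curvature
at least $1$ for every $p$. Then the $\bar\partial$-equation for closed $E_p$-valued
$(0,q)$-forms, $q\geq1$, is solvable with a uniform $L^2$ bound on every convex open
set \cite[Theorem VIII.6.1]{Dem}.

Put $\rho_j:=(\theta/4)^j$ for $0\leq j\leq2\kappa+2$. Fix a lattice so fine that the
balls of radius $\rho_{2\kappa+2}/2$ about its points cover $\CC^\kappa$. A {\it
cochain of level $j$} is a holomorphic \v Cech cochain for the cover by the balls of
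radius $\rho_j$ about these points. Its norm is the $\ell^2$ sum of the weighted $L^2$
norms of its components. We use two facts, with bounds independent of $N$.

(a) A cochain of level $j$ in $\cR_p$ is, at level $j+1$, the image of a cochain in
$E_p\otimes\cO$ of comparable norm. Indeed, if $y\in\bigcap_i\BB(x_i,\rho_{j+1})$,
then
$$
\bigcap_i\BB(x_i,\rho_{j+1})\subset\BB(y,\theta\rho_j/2),\qquad
\BB(y,3\rho_j/4)\subset\bigcap_i\BB(x_i,\rho_j).
$$
On these balls, $\Phi$ differs by $O(1)$ from the real part of an affine function,
which is absorbed by multiplying by an exponential. Now apply the submean inequality,
and then \eqref{local}, transported to $\BB(y,\rho_j/2)$ by an affine map.

(b) A cocycle of degree $q\geq1$ in $E_p\otimes\cO$ is the coboundary of a cochain of
the same level and of comparable norm. This is the usual proof of the Dolbeault
isomorphism with bounds \cite[\S7.6]{Ho}, which uses only a periodic partition of
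unity and the $\bar\partial$-estimate above.

It follows that a cocycle $f$ of degree $q\geq1$ and level $j$ in $\cR_p$ is, at level
$j+\kappa+1-p$, the coboundary of a cochain in $\cR_p$ of norm at most $C\|f\|$. We
prove this by descending induction on $p$, starting from $\cR_{\kappa+1}=0$. By (a),
write $f=\sd F$. The coboundary $\check\delta F$ is a cocycle in $\cR_{p+1}$, so
$\check\delta F=\check\delta F'$ with $F'$ in $\cR_{p+1}$. By (b),
$F-F'=\check\delta F''$, and hence $f=\check\delta(\sd F'')$.

{\it Step 3. The cutoff.}
Consider the $0$-cochain $f_x:=\phi(x)G$ of level $0$ in $\cR_0$. In the coordinates
$w$, the function $\phi$ has Lipschitz constant $O(N^{-1/2})$, and for large $N$ all
unit balls meeting its support lie in $U'$. Therefore
$\|\check\delta f\|\leq CN^{-1/2}\|G\|_{\varphi,U'}$. By Step 2,
$\check\delta f=\check\delta g$ for a cochain $g$ in $\cR_0$ which obeys the same
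bound. The functions $f_x-g_x$ patch to an entire section $G'$ of $\cR_0$ with
$\|G'-\phi G\|_{\varphi,\CC^\kappa}\leq CN^{-1/2}\|G\|_{\varphi,U'}$. By (a), write
$G'=\sd F$, and by Step 2 write $\check\delta F=\check\delta F'$ with $F'$ in $\cR_1$.
Then $H:=F-F'$ is an entire $E_0$-valued function, of norm at most
$C\|G\|_{\varphi,U'}$, and $\sd H=G'$.

Finally, $E_0$ is the space of polynomials of degree at most $r$ in $\mathfrak a$. Let
$a_1,\ldots,a_m$ be a fixed basis of it and $H_j$ the coordinates of $H$. Since
$|H_j(x)|\leq CN^C|H(x)|_x$ on $U$, the proof is complete.
\end{proof}

\section{Essential normality of central polynomials}

In this section we prove the first part of the main result. We begin by lifting
central elements to essentially normal operators on the full Fock space.

Let $c\in\cP_r$, $r\geq1$. For $0\leq j\leq m$, let $\iota_j^c:\cP_m\to\cP_{m+r}$
insert $c$ after the first $j$ letters of each word. Define a bounded operator on
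$F^2$ by
$$
J_c|_{\cP_m}:=\frac1{m+1}\sum_{j=0}^m\iota_j^c .
$$
If $c'\in\cP_{r'}$, then $\iota_j^{c*}\iota_k^{c'}$ equals
$\iota^{c'}_{k-r}\iota_j^{c*}$ for $k\geq j+r$, and equals
$\iota_k^{c'}\iota^{c*}_{j-r'}$ for $j\geq k+r'$. This matches all but $O(m)$ of the
terms of $J_c^*J_{c'}$ with those of $J_{c'}J_c^*$. We also have
$\iota_j^{c*}W_i=W_i\iota_{j-1}^{c*}$ for $j\geq1$. Hence
\begin{equation}\label{Jcomm}
\|[J_c^*,J_{c'}]|_{\cP_m}\|=O(1/m),\qquad\|[J_c^*,W_i]|_{\cP_m}\|=O(1/m).
\end{equation}
If $c$ is central modulo a homogeneous ideal $\cQ$, then $J_cf\equiv cf$ modulo $\cQ$,
that is, $PJ_c=c(\bS)P$. Set $\Gamma_c:=(I-P)J_cP$. For such $c$ and $c'$, we have
\begin{equation}\label{compress}
[c(\bS)^*,c'(\bS)]=P[J_c^*,J_{c'}]P-\Gamma_c^*\Gamma_{c'},\qquad
[c(\bS)^*,\bS_i]=P[J_c^*,W_i]P-\Gamma_c^*W_iP .
\end{equation}
For the rest of this section, we assume that $\cI_n\subset\cQ$.

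\begin{lemma}\label{intertwine}
Let $c\in\cZ_n\cap\cP_r$. If $u$ is supported in a fixed compact set and $|m-N|$ is
bounded, then
$$\|J_c(B_N^*u)_m-(B_N^*(cu))_{m+r}\|\leq CN^{-1/2}\|u\|_\cM .$$
\end{lemma}

\begin{proof}
The circle action preserves $\lambda$ and the metric. Passing to a Fourier component,
we may assume that $u(e^{it}X)=e^{imt}u(X)$, so that $B_N^*u\in\cP_m$. On each $\cP_l$
set $\hat J:=((l+r)!/(l!N^r))^{1/2}J_c$. Then $B_N\hat Jf=cB_Nf$ as sections, and so
$\hat J^*B_N^*=B_N^*\bar c$. In the degrees involved, $\hat J=J_c+O(1/N)$. Expanding
the square, we get
$$
\|\hat JB_N^*u-B_N^*(cu)\|^2=\langle[\hat J^*,\hat J]B_N^*u,B_N^*u\rangle
+\big\langle(c\Pi_N\bar c+\bar c\Pi_Nc-|c|^2\Pi_N-\Pi_N|c|^2)u,u\big\rangle .
$$
The first term is $O(N^{-1})\|u\|_\cM^2$ by \eqref{Jcomm}. The operator in the second
has kernel $-|c(x)-c(y)|^2\bK_N(x,y)$, and has norm $O(1/N)$ by Lemma \ref{kernel}(i)
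and the Schur test.
\end{proof}

The next lemma says that the Toeplitz operators $B_N^*\phi B_N$ almost preserve the
ideal.

\begin{lemma}\label{ideal}
Let $\phi\in C_c^\infty(\cM)$. Then
$$\|P(B_N^*\phi B_Ng)_N\|\leq CN^{-1/2}\|g\|,\qquad g\in\cQ .$$
\end{lemma}

\begin{proof}
Through any irreducible tuple, choose an affine subspace $z\mapsto X(z)$,
$z\in\CC^\kappa$, transversal to its similarity class. A small ball $U$ about $z=0$ is
a chart of $\cM$ over which the bundle is trivial. We take $U$ so small that, near
$\overline U$, some conductor $b$ has no zeros and some $n^2$ words in $X(z)$ form a
basis of $M_n$. Patching $\lambda$ with its quadratic Taylor polynomial, we may also
assume that $\lambda|_U$ extends to a weight $\varphi_0$ of the kind considered in
Section~3. By a partition of unity, it suffices to treat $\phi=b\phi'$ with
$\phi'\in C_c^\infty(U)$. Let $\|g\|=1$ and $r:=\deg b$.

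Let $\mathfrak a\subset\CC[z]$ be generated by the entries of the matrices $q(X(z))$,
$q\in\cQ$. Choose $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on a
neighborhood $U'$ of $\supp\phi'$. Apply Proposition \ref{cutoff} to the entries of
$G:=B_Ng$, with the cutoff $\phi'$ and the weight
$\varphi:=\varphi_0-\epsilon(1-\chi)$, where $\epsilon>0$ is small. This weight equals
$\lambda$ on $U'$, is at most $\lambda$ on $U$, and equals $\lambda-\epsilon$ on
$U\setminus\supp\chi$. Near $\overline U$, the matrix units are holomorphic linear
combinations of words. Hence each $a_je_{kl}$ is a holomorphic linear combination of
elements of $\cQ$. Using \eqref{bessel}, we obtain finitely many fixed homogeneous
$q_j\in\cQ$ and scalar holomorphic sections $H_j$, concentrated in $U$, such that
$$
\Big\|\sum_jq_jH_j-\phi'G\Big\|_U=O(N^{-1/2}).
$$
By Proposition \ref{sampling}(i), there are $u_j$ with
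$\|H_j-\Pi_Nu_j\|_U=O(N^{-1})$ and with $B_N^*u_j$ localized in $U$. Define a formal
power series $g'$ by the identity $B_Ng'=\sum_jq_j\cdot B_N(B_N^*u_j)$ of formal
series. All the homogeneous components of $g'$ lie in $\cQ$. The series
$f:=g'-B_N^*(\phi'G)$ is localized in $U$, and Lemma \ref{reproduce} shows that
$\|B_Nf\|_U=O(N^{-1/2})$. By Proposition \ref{sampling}(ii),
$\|P(bf_{N-r})\|=O(N^{-1/2})$. Since $P(bg'_{N-r})=0$, this means that
$$
\|PJ_b(B_N^*(\phi'G))_{N-r}\|=O(N^{-1/2}).
$$
Lemma \ref{intertwine} completes the proof.
\end{proof}

We now show that the part of a vector which is not seen on compact subsets of $\cM$ is
almost annihilated by the conductors. This is what allows us to avoid any analysis at
the reducible tuples.

\begin{lemma}\label{escape}
Let $b$ be a conductor and $\epsilon>0$. There are $U\Subset\cM$ and $C$ such that,
for all large $N$ and all $\xi\in\cP_N$ orthogonal to $\cI_n$,
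$$\|J_b^*\xi\|^2\leq\epsilon\|\xi\|^2+C\|\xi\|\,\|B_N\xi\|_U .$$
\end{lemma}

\begin{proof}
We may assume that $\|b\|=\|\xi\|=1$. Let $r:=\deg b$, $M:=\lfloor N/r\rfloor$, and
$\delta:=\epsilon/2$. The maps $V_j:=\iota^b_{(j-1)r}$ are isometries, and their range
projections commute. Let $\nu_m:=\sum_{j\leq m/r}V_jV_j^*$ be the operator on $\cP_m$
which counts the blocks of length $r$ equal to $b$. Then
$\nu_NV_j=V_j(\nu_{N-r}+1)$. Since $b$ is central modulo $\cI_n$, all the vectors
$V_j^*\xi$ are equal to $\xi':=J_b^*\xi$. Let $Q$ be the spectral projection of
$\nu_{N-r}$ for $[\delta M,\infty)$, and put $f:=Q\xi'$. We have
$\nu_N\leq\delta M+1+\sum_jV_jQV_j^*$. Taking the expectation in $\xi$ and dividing by
$M$, we get
\begin{equation}\label{count}
\|\xi'\|^2\leq\delta+M^{-1}+\langle f,\xi'\rangle=\delta+M^{-1}+\langle bf,\xi\rangle .
\end{equation}

We claim that $f$ is localized. Let $X\in\Sigma$, let $h,k\in\CC^n$ be unit vectors,
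and let $\Psi_m\in\cP_m$ represent the functional $g\mapsto\langle g(X)h,k\rangle$.
Then $\|\Psi_m\|^2\leq\sum_{|\alpha|=m}\|X_\alpha^*k\|^2=1$ and
$V_j^*\Psi_m=\overline{b(X)}\Psi_{m-r}$. Put $l:=\lceil\delta M\rceil$. The projection
$Q$ is dominated by the sum of all products of $l$ distinct projections $V_jV_j^*$.
Therefore $\|Q\Psi_{N-r}\|^2\leq2^M|b(X)|^{2l}$. It follows that $\|f(X)\|\leq1$ on
$\Sigma$, and that $\|f(X)\|^2\leq2^{-M}$ if $|b(X)|\leq2^{-1/\delta}$. Moreover,
$$
e^{-Ns^2}\|B_Nf(sX)\|^2=\frac{(Ns^2)^{N-r}e^{-Ns^2}}{(N-r)!}\,\|f(X)\|^2,\qquad s>0,
$$
and the first factor on the right is at most $1$ and is exponentially small for
$s\notin[1/2,2]$. Since $b$ vanishes at the reducible tuples, the tuples $sX$ with
$X\in\Sigma$, $|b(X)|\geq2^{-1/\delta}$, and $s\in[1/2,2]$ represent a compact set
$K\subset\cM$. Thus $f$ is localized in any open $U\Subset\cM$ containing $K$.

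Take $u$ as in Proposition \ref{sampling}(ii). By \eqref{bessel}, $\|u\|_U\leq C$.
Since $\xi\perp\cI_n$, Lemma \ref{intertwine} gives
$$
\langle bf,\xi\rangle=\langle J_b(B_N^*u)_{N-r},\xi\rangle+O(N^{-1})
=\langle bu,B_N\xi\rangle_U+O(N^{-1/2}).
$$
Together with \eqref{count}, this proves the lemma.
\end{proof}

\begin{theorem}\label{main}
Let $\cQ$ be a proper homogeneous ideal containing $\cI_n$. Then $[c(\bS)^*,\bS_i]$ is
compact for every $c\in\cZ_n$ and every $i$.
\end{theorem}

\begin{proof}
We may assume that $c$ is homogeneous. By \eqref{Jcomm} and \eqref{compress}, it
suffices to show that $\Gamma_c\psi\to0$ for every sequence of unit vectors
$\psi\in\cN_N$, $N\to\infty$. By Theorem \ref{conductor}, some power $b=c^m$ is a
conductor. Given $\epsilon>0$, take $U$ from Lemma \ref{escape}, and choose a circle
invariant $\chi\in C_c^\infty(\cM)$ with $0\leq\chi\leq1$ and $\chi=1$ on $U$. Write
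\begin{equation}\label{split}
\psi=\psi'+\xi,\qquad\psi':=B_N^*\chi B_N\psi .
\end{equation}
Both summands lie in $\cP_N$ and are orthogonal to $\cI_n$. For $g\in\cQ$, we have
$\langle B_N^*\phi B_N\psi,g\rangle=\langle\psi,P(B_N^*\bar\phi B_Ng)_N\rangle$.
Applying Lemma \ref{ideal} with $\phi=\chi$ and $\phi=c\chi$, together with Lemmas
\ref{intertwine} and \ref{reproduce}, we find that
\begin{equation}\label{three}
\|(I-P)\psi'\|+\|(I-P)J_c\psi'\|+\|B_N\xi\|_U=O(N^{-1/2}).
\end{equation}
Lemma \ref{reproduce} also gives
$\|\psi'\|^2=\|\chi B_N\psi\|_\cM^2+o(1)\leq\langle\psi',\psi\rangle+o(1)$, so that
$\limsup\|\xi\|\leq1$. By Lemma \ref{escape},
$$
\limsup\|J_c^{*m}\xi\|^2=\limsup\|J_b^*\xi\|^2\leq\epsilon .
$$
The vectors $\xi$ tend weakly to zero, and $J_c$ is essentially normal by
\eqref{Jcomm}. H\"older's inequality in the Calkin algebra therefore yields
$\limsup\|J_c\xi\|^2\leq\epsilon^{1/m}$. In view of \eqref{three},
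$\limsup\|\Gamma_c\psi\|^2\leq\epsilon^{1/m}$. Since $\epsilon$ is arbitrary, the
proof is complete.
\end{proof}

\section{Representations, Schatten estimates, and dilations}

In this section, we use Theorem \ref{main} to find the representations of
$C^*(\cV_\cQ)$. Note first that, if $X\in\Sigma$ is irreducible and $R$ is an operator
on $\CC^n\otimes\cH$, then
\begin{equation}\label{fixed}
\sum_i(X_i\otimes I)R(X_i\otimes I)^*=R\quad\Longrightarrow\quad R\in I\otimes B(\cH),
\end{equation}
because every slice of $R$ is a fixed point of $E_{X,X}$.

\begin{lemma}\label{point}
Let $T\in B(\cH)^d$ be annihilated by $\cI_n$, and assume that the operators $c(T)$,
$c\in\cZ_n$, are scalars, not all zero. Then there is an irreducible $X\in M_n^d$ such
that $f(X)\mapsto f(T)$, $f\in\cP$, is a well-defined homomorphism of $M_n$. If
$\sum T_iT_i^*=I$, then we can take $X\in\Sigma$, and $T$ is unitarily equivalent to
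$X\otimes I$.
\end{lemma}

\begin{proof}
By Theorem \ref{conductor}, there is a conductor $b_0$ with $b_0(T)\neq0$. The map
$p\mapsto(b_0p)(T)/b_0(T)$ is a character of the algebra of invariants, so it is the
evaluation at some $X$. Since $b_0(X)=b_0(T)\neq0$, the tuple $X$ is irreducible, and
we may take it balanced. Apply \eqref{cramer}, for this $X$, to the homogeneous
components of $f\in\cP$. Multiplying by $b_0$ and evaluating at $T$, we get
$b(X)f(T)=\sum_ip_i(X)e_i(T)$. If $f(X)=0$, then all $p_i(X)$ vanish, and so $f(T)=0$.
This proves the first assertion.

It follows that $T_i=G(X_i\otimes I)G^{-1}$ for some invertible $G$. If
$\sum T_iT_i^*=I$, then $R:=(G^*G)^{-1}$ satisfies the equation in \eqref{fixed}.
Pairing a slice of $R$ with $\sigma_X$ shows that $\lambda(X)=1$. By \eqref{fixed},
$R$ commutes with $X\otimes I$, and $GR^{1/2}$ is the required unitary operator.
\end{proof}

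\begin{theorem}\label{structure}
Let $\cQ$ be a proper homogeneous ideal containing $\cI_n$, and let $\cJ$ be the
closed ideal of $C^*(\cV_\cQ)$ generated by $\cK$ and all $c(\bS)$, $c\in\cZ_n$.
\begin{enumerate}
\item[(i)] For each $X\in\partial_n\cV_\cQ$ there is a representation $\pi_X$ of
$C^*(\cV_\cQ)/\cK$ with $\pi_X(\bS_i)=X_i$.
\item[(ii)] An irreducible representation of $C^*(\cV_\cQ)$ which does not annihilate
$\cJ$ is equivalent to the identity representation or to some $\pi_X$.
\item[(iii)] The representations $\pi_X$ induce an isomorphism
$\cJ/\cK\cong C_0(\partial_n\cV_\cQ,M_n)^{U(n)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
An irreducible representation which is not equivalent to the identity representation
annihilates $\cK$. By Theorem \ref{main}, it maps every $c(\bS)$ to a scalar. Part
(ii) now follows from Lemma \ref{point}.

Let $X\in\partial_n\cV_\cQ$. Since $X$ has zero defect, \cite[Theorem 5.5]{Po2}
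provides a representation $\pi$ of $C^*(\cV_\cQ)/\cK$, on a space containing $\CC^n$,
with $\pi(\bS_i)^*|_{\CC^n}=X_i^*$. The subspace on which
$\pi(c(\bS))^*=\overline{c(X)}$ for all $c\in\cZ_n$ contains $\CC^n$, and it reduces
$\pi$ by Theorem \ref{main}. By Lemma \ref{point}, the restriction of $\pi(\bS)$ to
this subspace is a multiple of an irreducible $X'\in\Sigma$ with $c(X')=c(X)$ for all
$c$. Then $X'$ is similar to $X$, and hence unitarily equivalent to it. This proves
(i).

The coisometric points of $\cV_\cQ(\CC^n)$ form a compact set, and central polynomials
vanish at the reducible ones. Hence the $\pi_X$ map $\cJ/\cK$ into
$C_0(\partial_n\cV_\cQ,M_n)^{U(n)}$, and this map is injective by (ii). By the
Stone--Weierstrass theorem, the functions $c\,\overline{c'}$ span a dense subalgebra
of $C_0(\partial_n\cV_\cQ/U(n))$. The images of the operators
$c(\bS)\bS_\alpha c'(\bS)^*$ span a module over this subalgebra whose fibers are all
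equal to $M_n$. A partition of unity shows that this module is dense, which proves
(iii).
\end{proof}

\begin{theorem}\label{complete}
Let $\cQ$ be a proper homogeneous ideal containing $\cI_n$, and assume that $\cV_\cQ$
has no irreducible points of size less than $n$.
\begin{enumerate}
\item[(i)] The space $\partial_n\cV_\cQ$ is compact, and there is an exact sequence
$$
0\to\cK\to C^*(\cV_\cQ)\to C(\partial_n\cV_\cQ,M_n)^{U(n)}\to0
$$
in which $\bS_i$ is mapped to the coordinate function $X\mapsto X_i$.
\item[(ii)] If $z\in\cP$ is central modulo $\cQ$, then
$$\|[z(\bS)^*,\bS_i]|_{\cN_N}\|\leq\frac C{N+1}.$$
Consequently, $[z(\bS)^*,\bS_i]\in\mathcal S_p$ for every $p>\GK(\cP/\cQ)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A reducible point of $\cV_\cQ(\CC^n)$ has only zero composition factors, so it is
nilpotent and cannot be coisometric. Thus $\partial_n\cV_\cQ$ is compact. Consider the
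quotient of $\cP/\cQ$ by the ideal generated by $\cZ_n$. It is finitely generated and
satisfies the identities of $M_n$, so its simple modules have dimension at most $n$
and its Jacobson radical is nilpotent (\cite{Ra}, \cite{Ro}). By the hypothesis and
Theorem \ref{conductor}, the $Z_i$ act as zero on every simple module. Hence all long
words vanish in this quotient, and it cannot be represented by a row coisometry.
Therefore $\cJ=C^*(\cV_\cQ)$, and (i) follows from Theorem \ref{structure}.

To prove (ii), we first show that
\begin{equation}\label{central}
\|[c(\bS)^*,c'(\bS)]|_{\cN_N}\|=O(1/N),\qquad c,c'\in\cZ_n .
\end{equation}
Choose conductors $b_1,\ldots,b_l$ with no common zero on $\partial_n\cV_\cQ$. By (i),
there is $\epsilon_0>0$ such that $\sum_jb_j(\bS)b_j(\bS)^*\geq\epsilon_0$ on $\cN_N$
for large $N$. Applying Lemma \ref{escape} to each $b_j$, with
$\epsilon=\epsilon_0/(2l)$, we find $U\Subset\cM$ such that
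\begin{equation}\label{lower}
\|\zeta\|\leq C\|B_N\zeta\|_U,\qquad\zeta\in\cN_N,\ N\text{ large}.
\end{equation}
Split a unit vector $\psi\in\cN_N$ as in \eqref{split}, with $\chi=1$ on $U$. The
estimate \eqref{three} holds for every homogeneous $c\in\cZ_n$. It shows that
$(I-P)\xi=-(I-P)\psi'$ is $O(N^{-1/2})$, and then \eqref{lower}, applied to
$\zeta=P\xi$, gives $\|\xi\|=O(N^{-1/2})$. Using \eqref{three} again, we obtain
$\|\Gamma_c\psi\|=O(N^{-1/2})$. Now \eqref{central} follows from \eqref{compress}.

Next, let $z$ be homogeneous and central modulo $\cQ$, and assume that
\begin{equation}\label{assume}
\|[z(\bS)^*,c(\bS)]|_{\cN_N}\|=O(1/N),\qquad c\in\cZ_n .
\end{equation}
Set $\epsilon_N:=\max_i\|[z(\bS)^*,\bS_i]|_{\cN_N}\|$, and suppose that $N\epsilon_N$
is unbounded. Let $N_k$ maximize $N\epsilon_Ne^{-N/k}$. Then
$N_k\epsilon_{N_k}\to\infty$, $N_k\to\infty$, and
$\limsup_k\epsilon_{N_k+a}/\epsilon_{N_k}\leq1$ for every $a\in\ZZ$. Fix a free
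ultrafilter $\omega$ and form the Hilbert space
$\bigoplus_{a\in\ZZ}\prod_\omega\cN_{N_k+a}$. On this space the $\bS_i$ induce
operators $T_i$, which define a representation of $C^*(\cV_\cQ)/\cK$. The operators
$\epsilon_{N_k}^{-1}[z(\bS)^*,\bS_i]$ induce operators $D_i$ with
$\max_i\|D_i\|=1$. Since $z(\bS)^*$ commutes with the $\bS_i^*$, we have
$\sum D_iT_i^*=0$. By the Leibniz rule, the tuple
$$
\hat T_i:=\begin{bmatrix}T_i&D_i\\0&T_i\end{bmatrix}
$$
is annihilated by $\cQ$, and \eqref{assume} gives $c(\hat T)=c(T)\oplus c(T)$ for
$c\in\cZ_n$. Thus the normal operators $c(T)$ commute with all $T_i$ and $D_i$. By
Fuglede's theorem, they are central in $C^*(T,D)$.

Pass to an irreducible representation of $C^*(T,D)$ in which some $D_i$ is nonzero.
The operators $c(T)$ become scalars, and by (i) they are not all zero. By Lemma
\ref{point}, we may assume that $T=X\otimes I$ with $X\in\Sigma$ irreducible, and the
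upper right entry of $f(\hat T)$ defines a derivation of $M_n$. Such a derivation is
inner, so $D_i=RT_i-T_iR$ for some operator $R$. The relation $\sum D_iT_i^*=0$
becomes $R=\sum T_iRT_i^*$. By \eqref{fixed}, all $D_i$ vanish, which is a
contradiction.

Thus \eqref{assume} implies the estimate in (ii). By \eqref{central}, that estimate
holds for all central polynomials. The Leibniz rule then gives
$\|[c(\bS)^*,z(\bS)]|_{\cN_N}\|=O(1/N)$ for every $z\in\cP$. Taking adjoints, we see
that \eqref{assume} holds for every homogeneous central $z$, and the estimate follows
in general. Finally, $\sum_N(N+1)^{-p}\dim\cN_N<\infty$ for $p>\GK(\cP/\cQ)$. The
proof is complete.
\end{proof}

The next corollary makes Popescu's dilation explicit. It also verifies the spanning
condition under which the dilation is minimal and unique (see the end of Section~5 in
\cite{Po2}).

\begin{corollary}
Under the hypotheses of Theorem \ref{complete},
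$$C^*(\cV_\cQ)=\overline{\operatorname{span}}\,\{\bS_\alpha\bS_\beta^*\}.$$
Every $T\in\cV_\cQ(\cH)$, with $\cH$ separable, is the compression to a co-invariant
subspace of $(\bS\otimes I)\oplus V$, where $V$ is a direct integral of points of
$\partial_n\cV_\cQ$.
\end{corollary}

\begin{proof}
The closed span contains $\cK$ by \cite[Theorem 2.1]{Po2}, and it is dense modulo
$\cK$ by the proof of Theorem \ref{structure}(iii). The second assertion follows from
\cite[Theorem 5.5]{Po2} and Theorem \ref{complete}(i).
\end{proof}

As an example, let $\cP/\cQ$ be a three-dimensional Sklyanin algebra, with relations
$$
\alpha Z_iZ_{i+1}+\beta Z_{i+1}Z_i+\gamma Z_{i+2}^2=0,\qquad i\in\ZZ/3,
$$
and assume that the associated translation of an elliptic curve has finite order $n$
prime to $3$. This algebra is a domain of PI degree $n$. Its center is the coordinate
ring of a hypersurface $\mathcal Y\subset\CC^4$ which is singular only at the origin.
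Its nontrivial simple modules have dimension $n$ and are parametrized by
$\mathcal Y\setminus\{0\}$ (see \cite{WWY}). By Theorem \ref{complete},
$C^*(\cV_\cQ)/\cK$ is an $n$-homogeneous $C^*$-algebra over the link of $\mathcal Y$,
which is a compact $5$-manifold, and $[z(\bS)^*,\bS_i]\in\mathcal S_p$ for all central
$z$ and all $p>3$.

We end this section with a result in which $\cQ$ is not assumed to contain $\cI_n$.

\begin{corollary}\label{azumaya}
Let $\cQ$ be a proper homogeneous ideal such that $A=\cP/\cQ$ is semiprime or
noetherian. Let $z\in A$ be central and homogeneous of positive degree, and assume
that $A[z^{-1}]$ is a nonzero Azumaya algebra of constant rank $n^2$. Then
$[z(\bS)^*,\bS_i]$ is compact for every $i$.
\end{corollary}

\begin{proof}
By \eqref{compress}, $z(\bS)^*$ is hyponormal modulo $\cK$, and the same is true for
every homogeneous ideal containing $\cQ$. Let $\cQ'$ be the kernel of
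$\cP\to A[z^{-1}]$ and $\bS'$ its universal model. Then $\cI_n\subset\cQ'$. Every
simple quotient of $A[z^{-1}]$ is isomorphic to $M_n$ and is given by an irreducible
tuple, so $\cZ_n$ generates the unit ideal of $A[z^{-1}]$. Hence a power of $z$ lies
in the ideal generated by $\cQ'$ and $\cZ_n$. In an irreducible representation of
$C^*(\cV_{\cQ'})/\cK$, the operator $z(\bS')$ is therefore either scalar, by Theorem
\ref{structure}, or nilpotent. A nilpotent hyponormal operator is zero. Thus $z(\bS')$
is essentially normal.

Under either hypothesis on $A$, a fixed power of $z$ annihilates $\cQ'/\cQ$. With
respect to $\cN_{\cQ'}$ and its complement in $\cN_\cQ$, we have
$$
z(\bS)=\begin{bmatrix}z(\bS')&0\\R&R'\end{bmatrix}
$$
with $R'$ nilpotent. The hyponormality of $z(\bS)^*$ modulo $\cK$ shows first that $R$
is compact and then that $R'$ is compact. Hence $z(\bS)$ is essentially normal, and we
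conclude by Fuglede's theorem in the Calkin algebra.
\end{proof}

\section{A matrix variety whose $C^*$-algebra is not of type I}

One might expect the whole center to be essentially normal whenever $\cP/\cQ$ is a
finite module over it. In this section, we show that this is false. In particular, the
hypothesis on points of smaller size in Theorem \ref{complete} and the Azumaya
hypothesis in Corollary \ref{azumaya} cannot be omitted.

\begin{theorem}\label{wild}
There is a homogeneous ideal $\cQ\supset\cI_3$ in ten indeterminates such that
\begin{enumerate}
\item[(i)] $\cP/\cQ$ is prime, noetherian, and a finite module over its center;
\item[(ii)] $z(\bS)$ is not essentially normal for some central element $z$ of degree
one;
\item[(iii)] $C^*(\cV_\cQ)$ is not of type I.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e_{pq}$, $0\leq p,q\leq2$, be the matrix units, and let $(\alpha_p,\beta_p)$ be
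$(1,1)$, $(4,2)$, $(2,6)$ for $p=0,1,2$. Let $\cQ$ be the kernel of the homomorphism
$\cP\to M_3(\CC[u,v,s])$ which sends the indeterminates to
$$
\sqrt{\alpha_p}\,ue_{pp},\quad\sqrt{\beta_p}\,ve_{pp}\quad(p=0,1,2),\qquad
se_{01},\quad se_{10},\quad se_{02},\quad se_{20}.
$$
Its image $A$ contains the central elements $u,v,s^2$, so it is a finite module over
$\CC[u,v,s^2]$. It is prime because it spans $M_3$ over the field $\CC(u,v,s)$. This
proves (i).

Each nonempty word is mapped to a nonnegative multiple of a monomial
$\mu=u^iv^js^ke_{pq}$. The monomials which occur are therefore orthogonal in
$\cN_\cQ$, and $\|\mu\|^{-2}$ is the sum of the squares of the multiples that occur.
In particular, the closed span $\mathcal L$ of the vectors
$\mu_{ij}:=u^iv^js^2e_{00}$ reduces $u(\bS)$ and $v(\bS)$. Put
$\ell_p:=\alpha_px+\beta_py$. Then $w(i,j):=\|\mu_{ij}\|^{-2}$ is the coefficient of
$x^iy^j$ in
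$$
\frac1{(1-\ell_0)^2}\Big(\frac1{1-\ell_1}+\frac1{1-\ell_2}\Big).
$$
Write $w=w_1+w_2$ accordingly. For $p=1,2$,
$$
\frac{w_p(i,j)}{\binom{i+j}i\alpha_p^i\beta_p^j}
=\sum_{l=0}^{i+j}(l+1)\sum_{a+b=l}
\frac{\binom la\binom{i+j-l}{i-a}}{\binom{i+j}i}\,\alpha_p^{-a}\beta_p^{-b}.
$$
The inner sum is at most $2^{-l}$. Let $\tau:=\log3/\log6$. By dominated convergence,
the ratio tends to a limit $h_p>0$ as $i+j\to\infty$ and $i/(i+j)\to\tau$.

Choose integers $i_k,j_k\to\infty$ with $2^{i_k}3^{-j_k}\to1$. Then
$i_k/(i_k+j_k)\to\tau$, and for each $(a,b)\in\ZZ^2$,
$$
\frac{w(i_k+a,j_k+b)}{\binom{i_k+j_k}{i_k}2^{i_k}6^{j_k}}\longrightarrow
h_2\Big(\frac2\tau\Big)^a\Big(\frac6{1-\tau}\Big)^b\big(1+t(a,b)\big),\qquad
t(a,b):=\frac{h_1}{h_2}\,2^a3^{-b}.
$$
Identify $\mu_{ij}/\|\mu_{ij}\|$ with the basis vector of $\ell^2(\ZZ^2)$ at
$(i-i_k,j-j_k)$. As $k\to\infty$, the operators $u(\bS)|_{\mathcal L}$ and
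$v(\bS)|_{\mathcal L}$ converge $*$-strongly to
$$
T_1=U_1\Big(\frac\tau2\cdot\frac{1+t}{1+2t}\Big)^{1/2},\qquad
T_2=U_2\Big(\frac{1-\tau}2\cdot\frac{1+t}{3+t}\Big)^{1/2},
$$
where $U_1,U_2$ are the coordinate shifts. Compact operators converge strongly to zero
under these identifications. Since $T_1$ is not normal, (ii) holds with $z=u$.

It also follows that $\mathcal B:=C^*(T_1,T_2)$ is a quotient of a $C^*$-subalgebra of
$C^*(\cV_\cQ)$. By polar decomposition, $\mathcal B$ is generated by $U_1,U_2$ and the
multiplication operators $F(t)$, $F\in C[0,\infty]$. Since $t$ is injective on $\ZZ^2$,
the algebra $\mathcal B$ is irreducible. The diagonal of each element of $\mathcal B$
has the form $F(t)$ with $F$ continuous, and the range of $t$ is dense in
$[0,\infty]$. A positive compact operator in $\mathcal B$ therefore has zero diagonal,
and is zero. Thus $\mathcal B$ is irreducible and contains no nonzero compact
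operator, so it is not of type~I. Since subalgebras and quotients of type~I algebras
are of type~I \cite[Chapter 6]{Ped}, this proves (iii).
\end{proof}

\end{document}
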